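\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Oh}{\mathcal O}
\newcommand{\gM}{\mathfrak M}
\newcommand{\tE}{\mathsf E}
\newcommand{\tZ}{\mathsf Z}
\newcommand{\tW}{\mathsf W}
\newcommand{\tN}{\mathsf N}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\ord}{ord}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\title{The boundary divisors of the Gieseker component of $\overline{\gM}_{1,3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
We determine all boundary divisors in the stable compactification of the moduli space of surfaces of general type with $K^2=1$ and $\chi=3$. There are exactly $58$. The general surface is irreducible for $3$ of them, has two components for $33$, and has three components for $22$.
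\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Stable surfaces \cite{KSB,Ale94} compactify Gieseker's moduli spaces \cite{Gie} in the way that stable curves compactify $M_g$. For curves the list of boundary divisors is elementary. For surfaces it is known only in special situations, such as the abelian covers treated in \cite{AP}.

A standard test case is that of I-surfaces, which have $K^2=1$, $p_g=2$ and $q=0$. Their moduli space $\gM_{1,3}$ is irreducible of dimension $28$. Let $\overline\gM$ be its closure in the moduli space $\overline\gM_{1,3}$ of stable surfaces. Gorenstein degenerations give no boundary divisor \cite{FPR}. The T-singularities $\frac14(1,1)$ and $\frac1{18}(1,5)$ give two \cite{FPRR}. Coughlan, Franciosi, Pardini, Rana and Rollenske \cite{CFPRR} obtained a third by smoothing the cuspidal surfaces of Rana and Urz\'ua \cite{RU}, which have a point $\frac1{25}(1,14)$. Gallardo, Pearlstein, Schaffler and Zhang \cite{GPSZ} constructed eight more from exceptional unimodal singularities (see also \cite{RT}), and a twelfth appears in \cite{CFPR}. To our knowledge no upper bound for the number of divisors was available. Here we complete the list.

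\begin{thm}\label{main}
The boundary $\overline\gM\setminus\gM_{1,3}$ has exactly $58$ irreducible components of dimension $27$. They are listed in Table \ref{list}. The general surface is irreducible in row {\rm I}, has two components in rows {\rm II--V}, and has three components in rows {\rm VI--VIII}.
\end{thm}

\begin{table}[ht]
\caption{The boundary divisors of $\overline\gM$}\label{list}
\small
\begin{tabular}{llllr}
\toprule
Row & $B$ contains & Bad points & Moduli & Number\\
\midrule
I & \multicolumn{2}{l}{the three T-divisors} & $27$ & 3\\
\midrule
II & & $\tE(\lambda)$, $2<\lambda<5$ & $(28-c)+(c-1)$ & 11\\
 & & $\tZ(\lambda)$, $1<\lambda<3$ & $(28-c)+(c-1)$ & 7\\
 & & $\tW(\lambda)$, $1<\lambda<2$ & $(28-c)+(c-1)$ & 5\\
III & a conic & $\tE(4)$; $\tZ(7/2)$ & $9+18$; $7+20$ & 2\\
IV & a double conic & $\tE(5)$; $\tE(6)$ & $7+20$; $6+21$ & 2\\
 & & $\tZ(4)$; $\tZ(5)$ & $6+21$; $5+22$ & 2\\
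V & a double line & $\tE(3)$, $j=6,7,8$ & $(22-j)+(5+j)$ & 3\\
 & & $\tZ(2)$, $j=6$ & $15+12$ & 1\\
\midrule
VI & & $\tZ(2)\to\tE(3)$, $j=8$ & $14+0+13$ & 1\\
 & & $\tW(3/2)\to\tE(3)$, $j=7,8$ & $(21-j)+1+(5+j)$ & 2\\
VII & a double conic & two, each $\tE(3)$, $\tZ(2)$ or $\tW(3/2)$, & $(7-\delta_1-\delta_2)$ & 18\\
 & & with $j_1+j_2=10$ and $j_i<d_i$ & $\quad+\sum(5+\delta_i+j_i)$ & \\
VIII & a double cubic & two $\tE(3)$, $(j_1,j_2)=(7,8)$ & $2+12+13$ & 1\\
\bottomrule
\end{tabular}
\end{table}

The table is read as follows. An I-surface is a double cover of the quadric cone, and $B$ is a limit of branch curves. A point is \emph{bad} if the double cover is not semi-log-canonical above it. In the stable limit each bad point is replaced by a new component, its \emph{tail}. An arrow means that the tail has a bad point of its own. The types and the numbers $c,d,\delta$ are defined in Section \ref{prelim}, and the height $j$ in Section \ref{heights}. The fourth column distributes the $27$ moduli among $B$ and the tails.

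The theorem is the combination of the following results.
\begin{enumerate}
\item Every degeneration of the generic I-surface has a model with at most two bad points, and explicit weighted blow-ups make it log canonical. The remaining flips create no moduli. (Section \ref{reduction})
\item The tails above a bad point have no more moduli than expected, unless a double component of the branch curve runs through one of them. The excess can then be computed. (Sections \ref{useful} and \ref{tails})
\item A limit with $27$ moduli belongs to one of $58$ cases. (Section \ref{upper})
\item Each case gives exactly one divisor, and these are distinct. (Section \ref{exist})
\end{enumerate}
In particular, the three T-divisors are the only boundary divisors whose general surface is irreducible. We do not classify boundary components of higher codimension, nor the other components of $\overline\gM_{1,3}$. Our list disagrees with one statement of \cite{CFPR}; see Remark \ref{typeB}.

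Stable reduction by weighted blow-ups goes back to Shah \cite{Sha} and Hassett \cite{Has}, and it was applied to I-surfaces in \cite{GPSZ}. Our use of Bogomolov--Sommese vanishing follows Hacking and Prokhorov \cite{HP}. Counting elliptic surfaces by the branch points of the $j$-map is also a known method \cite{Klo}, and the toric degenerations are those of \cite{Ale02}.

\section{Preliminaries}\label{prelim}

Let $k\supseteq\CC$ be algebraically closed. The \emph{number of moduli} of an object over $k$ is the transcendence degree over $\CC$ of its smallest algebraically closed field of definition. Suppose that the object lies in an $n$-dimensional family on which a group of dimension $n'$ acts by isomorphisms, and that its stabiliser is finite. Then it has at most $n-n'$ moduli.

Let $Q=\PP(1,1,2)$, with coordinates $x_0,x_1,y$. Its automorphism group $G$ has dimension $7$. Curves of degree $1,2,3$ are called lines, conics and cubics. An I-surface is a hypersurface $z^2=f$ with $\deg f=10$, and its canonical class is the pull-back of $K_Q+\frac12(f=0)$. We put $x_0=1$ and $x_1=x$. The monomials $x^ay^b$ of $f$ are then the $36$ lattice points of the triangle $P$ with vertices $(0,0)$, $(10,0)$, $(0,5)$.

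Let $u=x_0y-x_1^3$. The monomials in $x_0,x_1,y,u$ not divisible by $x_0y$ form a basis of $k[x_0,x_1,y]$. For weights $(1,\lambda)$ on $(x,u)$ with $\lambda>3$, their initial terms are distinct in each degree. In degree $10$ these are the monomials $x^au^b$ in
\[P'=\{(a,b):\ 0\le a\le 15,\,10,\,6,\,1\ \text{ for }\ b=0,1,2,3\}.\]

Let $B=(f=0)$ be a curve without triple components on a surface $V$. A point is \emph{bad} if $(V,\frac12B)$ is not log canonical (lc) there. A smooth point $p$ of $V$ has one of the types of Table \ref{types} if, in suitable local coordinates of weights $(1,\lambda)$, the part $f_d$ of $f$ of lowest weight is as shown. Terms with fractional exponents are omitted, and at least one $s_i$ is nonzero. We put
\[\alpha=d-2\lambda,\qquad c_\alpha=\lceil2\alpha\rceil+\lceil3\alpha\rceil-1,\]
and write $v_p$ for the weighted order.

\begin{table}[ht]
\caption{Types of bad points}\label{types}
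\begin{tabular}{llllll}
\toprule
Type & Leading form $f_d$ & & $d$ & $\alpha$ & $c$\\
\midrule
$\tE(\lambda)$ & $y^3+s_2x^{2\lambda}y+s_3x^{3\lambda}$ & $\lambda>2$ & $3\lambda$ & $\lambda$ & $c_\alpha$\\
$\tZ(\lambda)$ & $x(y^3+s_2x^{2\lambda}y+s_3x^{3\lambda})$ & $\lambda>1$ & $3\lambda+1$ & $\lambda+1$ & $c_\alpha-1$\\
$\tW(\lambda)$ & $y^4+s_2x^{2\lambda}y^2+s_3x^{3\lambda}y+s_4x^{4\lambda}$ & $1<\lambda<2$ & $4\lambda$ & $2\lambda$ & $c_\alpha-1$\\
$\tN$ & binary quintic without triple factor & $\lambda=1$ & $5$ & $3$ & $13$\\
\bottomrule
\end{tabular}
\end{table}

A bad point of multiplicity at most $4$ has a triple tangent. By Weierstrass preparation and a Tschirnhaus transformation it has type $\tE$, $\tZ$ or $\tW$, unless $f$ has order at least $8$ for the weights $(1,2)$. In that case we call it \emph{deep}.

The form $f_d$ has no triple factor. If $\alpha$ is not an integer, it is reduced and has no moduli. The types with $\alpha=3$ are $\tE(3)$, $\tZ(2)$, $\tW(3/2)$, $\tN$. For these we put $\delta=0,1,2,3$ respectively, so that
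\[d=9,\,7,\,6,\,5,\qquad c=d+5+\delta.\]
Suppose that $B=2C+B'$ with $C$ smooth at $p$. By inversion of adjunction \cite[Thm.~4.9]{Kol}, $p$ is bad exactly when $(B'C)_p\ge3$. If $p$ has one of the four types, then $\alpha=(B'C)_p$. A deep point has $(B'C)_p\ge4$.

\begin{lem}\label{tangent}
Assume $\deg f(0,y)\le5$ and $\deg f_x(0,y)\le4$. Let the origin be a bad point of multiplicity at most $4$ with triple tangent $x=0$. Then either $x^2\mid f$, or the type is $\tZ(4/3)$, $\tZ(3/2)$, $\tW(5/4)$ or $\tW(4/3)$.
\end{lem}
\begin{proof}
Here $x$ has the larger weight. For the other types with $\lambda\le2$, and for deep points with the weight $\lambda=2$, the order of $f$ exceeds both $5$ and $4+\lambda$. If $\lambda>2$, the leading form for the weights $(2,1)$ is $(x-sy^2)^3$ or $y(x-sy^2)^3$. Since $\deg f(0,y)\le 5$, we have $s=0$. In all these cases no monomial $y^b$ or $xy^b$ can occur.
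\end{proof}

\section{Computing stable limits}\label{reduction}

\subsection{Strategy}
Let $D$ be an irreducible component of the boundary. Let $k$ be the algebraic closure of its function field, and let $R=k[[t]]$. Choose a family over $R$ whose generic fibre is the generic I-surface $z^2=f$ and whose stable limit $X_0$ is the generic point of $D$. Then $\dim D$ is the number of moduli of $X_0$. We choose a good limit of $f$, blow up until the family is lc, and count the moduli of the resulting components.

Finite base changes are made without comment. A bar denotes reduction modulo $t$, and $|\cdot|$ is the $t$-adic absolute value. For a power series it is the maximum over the coefficients.

\subsection{The root}

\begin{prop}\label{root}
In suitable coordinates $f$ has coefficients in $R$, and $B=(\bar f=0)$ has the following properties. It has no triple component, and the vertex of $Q$ is not bad. Every bad point has one of the types of Table \ref{types}, with $\alpha=3$ if it lies on a double line. If there is no point of type $\tN$, the stabiliser of $B$ in $G$ is finite.
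\end{prop}
\begin{proof}
View $f=\sum a_b(x_0,x_1)y^b$ as a binary quintic with roots $y_1,\dots,y_5$. We use two collections of polynomials in the $a_b$, all of the same degree $n$ and invariant under translations of $y$. The first consists of $\mathrm{SL}_2$-invariants whose common zeros are the quintics with a triple root. In each of their monomials the average of the indices $b$ is $5/2$. The second consists of powers of the elementary symmetric functions in the quantities $a_5(y_h-y_i)(y_j-y_l)$, with four distinct indices. Here the average is $3$. The second collection does not vanish at any quintic without a triple root, roots at infinity being allowed.

Let $J$ be the tuple of all products of one member of the first collection and four of the second. Its average index is $2.9$, and $J(f)$ consists of binary forms of degree $21n$ without common zero. By semistable reduction for $\mathrm{SL}_2$, we can choose $x_0,x_1$ so that the reduction of $J(f)$, suitably rescaled, has no common zero of order greater than $21n/2$. This condition does not depend on the choice of $y$.

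Use the Gauss absolute value on $k((t))(x)$, and extend the base so that the splitting field of $f$ has the same value group. Choose a quadric $q(x_0,x_1)$ minimising the radius of the smallest disc about $q$ that contains three roots. Translate and rescale $y$ so that this is the unit disc, and make $f$ primitive. Then $\deg_y\bar f\ge3$, and $\bar f$ is not divisible by the cube of a smooth conic. Nor is it divisible by the cube of an irreducible cubic. Otherwise $\bar a_5=\bar a_4=0$ and $\bar a_3$ has a triple root. The second collection then reduces to multiples of $\bar a_3^n$, not all zero, and the reduction of $J(f)$ has a zero of order at least $12n$.

Hence $J(\bar f)\ne0$, and it is the semistable reduction. So in any coordinates, and for any $\lambda\in\QQ$,
\begin{equation}\label{ss}
\bar f\ \text{ contains a monomial $x^ay^b$ with }\ a+\lambda b\le 2.1+2.9\lambda .
\end{equation}
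The value $\lambda=0$ excludes triple lines. If $\bar a_5=\bar a_4=0$, then $\lambda=-3$ shows that $\bar a_3$ has no triple root. In the orbifold chart at the vertex, $B$ therefore has multiplicity at most $4$ and no triple tangent, so the vertex is not bad. The values $1$ and $1\pm\epsilon$ show that points of multiplicity at least $5$ have type $\tN$. The value $1/4$ shows that a double line meets the residual curve with multiplicity at most $3$ at a bad point. Together with Lemma \ref{tangent} and the value $\lambda=2$, this excludes deep points.

The stabiliser acts on the pencil of lines with finite kernel and fixes a semistable tuple. So its identity component is trivial or $\mathbb G_m$. In the second case, in suitable coordinates, the Newton polygon is a lattice segment in $P$ through $(2.1,2.9)$. Such a segment lies on $a+b=5$, which gives a point of type $\tN$.
\end{proof}

We call $(Q,B)$, and also its blow-up at the bad points, the \emph{root}.

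\begin{lem}\label{two}
Let $B=2C+B'$. If $\deg C\ge2$, all bad points lie on $C$. If $\deg C=1$, at most one lies off $C$. In all cases $B$ has at most two bad points. If it has two, they lie on different lines and both have $\alpha<4$.
\end{lem}
\begin{proof}
Bad points off $C$ are isolated non-klt points of $(\frac12-\epsilon)B'$. Apply the connectedness theorem \cite[Thm.~5.48]{KM} to this divisor, adding a general line if $\deg C\ge2$. This proves the first two claims.

The divisor $(\frac12-\epsilon)B$ has degree less than $5$, and its multiplier scheme is finite. By Nadel vanishing, that scheme imposes independent conditions on $H^0(\Oh(1))=k^2$. It has positive length at every bad point, and length at least $2$ if $\alpha>4$. Suppose $\alpha=4$, so that $d\le12$. By Lemma \ref{tangent} there is a smooth conic $\Gamma$ with $v_p(\Gamma)\ge3$. If $\Gamma$ is not a double component, the same argument applies to $(\frac12-\epsilon)B+\frac92\epsilon\Gamma$, which gives length at least $2$ at $p$. If $\Gamma$ is double, a second bad point would give $4+3\le(B-2\Gamma)\Gamma=6$.
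\end{proof}

\subsection{Tails}
Let $p$ be a bad point with leading form $f_d$, and lift the local coordinates to $R$. Let $\omega>0$ be maximal such that $t^{-\omega d}f(t^\omega x,t^{\omega\lambda}y)$ is integral. It exists because the generic fibre is smooth. The reduction is a polynomial
\[g=f_d+\text{terms of lower weight}.\]
Let $U$ be the group of substitutions $(x,y)\mapsto(x+s,y+q(x))$ with $\deg q<\lambda$. The stabiliser of $f_d$ in $U$ is trivial. Choose a graded complement $S$ to the tangent space of $Uf_d$ in the space of polynomials of weight less than $d$. Counting monomials gives $\dim S=c$. By Hensel's lemma we can choose the coordinates so that the part of $f$ of weight less than $d$ lies in $S\otimes R$. Then $g\notin Uf_d$. We call $g$ the \emph{tail} of $p$. Its automorphism group is finite.

Any coordinates for which $g\notin Uf_d$ give the same tail. Indeed, up to substitutions that do not lower weights, two choices differ by an element of $U(tR)$. If its scale exceeded both radii $|t|^\omega$, its reduction at that scale would be a nontrivial element fixing $f_d$. So the larger ball is defined in both coordinate systems. If the other ball were smaller, the polynomial on the larger one would lie in $Uf_d$.

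Blow up $(x,y,t)$ with weights $(\omega,\omega\lambda,1)$. The new component is a weighted projective plane with branch curve $g=0$. It is attached along its curve at infinity, which we call the \emph{neck}. Since $f_d$ has no triple factor, inversion of adjunction shows that the family is lc along the neck. Here the boundary is the central fibre plus half the branch divisor.

A tail is a \emph{leaf} if it has no bad point. It is a \emph{bridge} if it has a bad point and is not reduced.

\begin{lem}\label{next}
A tail of type $\tN$ has at most one bad point. It is of one of the four types in Lemma \ref{tangent}, or it lies on a double line and has $\alpha=3$, $\delta\le2$.

For the other tails the bad points $p_i$ satisfy $\sum\alpha_i\le\alpha$. Their letters do not precede that of $p$ in the order $\tW,\tZ,\tE$, and $\alpha_i<\alpha$ if the letter is the same. All bad points of a bridge lie on a double section $y=q(x)$.
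\end{lem}
\begin{proof}
A tail of type $\tN$ is a plane quintic that is not a cone. Use the connectedness theorem and Lemma \ref{tangent}.

Otherwise the leading term of $g$ in $y$ is $y^4$, $(x-x_*)y^3$ or $y^3$. This gives the claim on letters, and shows that no bad point has a vertical triple tangent. Regard $g$ as a binary quartic in $y$. Its invariants $F,H\in k[x]$ have degrees at most $2\alpha$ and $3\alpha$, and they are not both zero. Below $p_i$ we have
\[\min(\tfrac12\ord F,\tfrac13\ord H)=\alpha_i.\]
This gives the inequality. A deep point would have minimum at least $4$, so none occurs on a tail of type $\tW$. If $p_i$ has the same letter and the same $\alpha$ as $p$, then $g\in Uf_d$. Finally, the only possible double component that is not a section is $y^2+\dots+x^3=0$, in type $\tW(3/2)$. It carries a bad point only if it is cuspidal, and then $g\in Uf_d$.
\end{proof}

So the process terminates, and the resulting family is lc. The stable family is the double cover of its relative lc model. For a component $V$ of the central fibre after the blow-ups, let $\Delta_V$ be the sum of its necks and half its branch curve.

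\begin{lem}\label{flips}
The surface $X_0$ is defined over every algebraically closed subfield $k'\subset k$ over which all the pairs $(V,\Delta_V)$ are defined. One may omit the pairs for which $K_V+\Delta_V$ is not big. One may also first contract a curve $C\subset V$ with $C^2<0$ and $(K_V+\Delta_V)C\le0$.
\end{lem}
\begin{proof}
A normalised component $(V^+,\Delta^+)$ of the central fibre of the lc model is birational to some $V$. On a common resolution write the pull-backs of $K_V+\Delta_V$ and $K_{V^+}+\Delta^+$ as $K+\Delta'$ and $K+\Delta''$. Restricting the corresponding inequality on the threefolds gives $\Delta'\ge\Delta''$. Hence $K_V+\Delta_V$ is big. Since $K+\Delta''$ is nef, the inequality persists after contracting $C$.

If a curve $\Gamma\subset V^+$ is exceptional over $V$, then $(\Delta'-\Delta'')\Gamma<0$. So $\Gamma$ has positive coefficient in $\Delta'$, as do the components of $\Delta^+$. Divisors with negative discrepancy over an lc surface pair arise from a log resolution by blowing up nodes of the boundary. They are therefore defined over $k'$. So are negative curves, and hence $(V^+,\Delta^+)$ and its double cover. Finally $X_0$ is determined by its normalisation and a gluing involution \cite[Prop.~5.3]{Kol}. The involution is an automorphism of a union of log curves of general type, so it is defined over $k'$.
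\end{proof}

\section{Useful results on branch curves}\label{useful}

\subsection{Double components}\label{heights}
Let $p$ have $\alpha=3$ and $f_d=y^2(x^3+\cdots)$. In type $\tN$ we assume that the tail is a bridge whose double line has direction $y=0$. Starting from $p$, pass through bridges until reaching a tail $g$ that is not a bridge. The number $\delta$ drops at each step. Translate $y$ so that $\deg g_y(x,0)\le2$. The \emph{height} of $p$ is
\[j=\max\bigl(1,\deg g(x,0)\bigr).\]
It is less than the weighted degree of $g$, so $j\le8$. The polynomial $g$ is supported on or to the left of the line through $(3,2)$ and $(j,0)$.

Zeros of a series in $R[[x]]$ are counted in the open unit disc.

\begin{lem}\label{local}
Write $f=\sum a_b(x)y^b=\sum f_{ab}x^ay^b$ near $p$, and assume $j\ge2$.
\begin{enumerate}
\item[(a)] If $f_{22}=f_{31}=f_{41}=0$ and $|f_{51}|^2\le|f_{60}|$, then $a_0\neq0$ and $a_0$ has at least $j$ zeros.
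\item[(b)] There is a unique $\gamma\in R[[x]]$ with $\ord\bar\gamma>\lambda$ such that $b_1=f_y(x,\gamma)$ is a polynomial of degree at most $2$. The series $b_0=f(x,\gamma)$ has at least $j$ zeros, and $|b_1|^2<|b_0|$.
\item[(c)] Assume $y^2\mid\bar f$ and $|\epsilon|^2\ge\max(|a_0|,|a_1|^2)$. Let $A_0,A_1$ be the reductions of $a_0/\epsilon^2$ and $a_1/\epsilon$. Then $x^3$ divides $A_1$, and $x^j$ divides $A_0-A_1^2/4\bar a_2$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Perform the blow-ups in the given coordinates. Let $r,\rho$ be the radii of $x,y$ at some step, so that $f$ has size $r^3\rho^2$. From $|f_{60}|r^6\le r^3\rho^2$ we get $|f_{51}|r^5\rho<r^3\rho^2$. So the polynomial obtained contains neither $x^2y^2$ nor any $x^iy$ with $i\ge3$. Every nontrivial $U$-translate of its leading form contains one of these. Hence the polynomial is the tail. For the same reason, if it is a bridge, its double section is $y=0$ and its bad point is the origin. We can therefore continue to the last tail, where $a_0$ reduces to a polynomial of degree $j$.

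(b) The curve $\bar f_y=0$ has a unique branch $y=\bar\gamma(x)$ of order greater than $\lambda$. Along it $\bar f_{yy}$ is $x^3$ times a unit, so Hensel's lemma gives $\gamma$. Replace $y$ by $y+\gamma$, translate $x$ to make $f_{22}=0$, and apply (a). The radii of the last tail give $|b_1|\le r\rho$ and $|b_0|\ge r^{3-j}\rho^2$.

(c) Now $\bar\gamma=0$. Write $f=b_0+b_1(y-\gamma)+b_2(y-\gamma)^2+\cdots$. If $|\epsilon|^2=\max(|b_0|,|\gamma|^2)$, then
\[A_1=-2\bar a_2\,\overline{\gamma/\epsilon},\qquad A_0=\overline{b_0/\epsilon^2}+\bar a_2\,\overline{\gamma/\epsilon}^{\,2}.\]
These are not both zero, so this $|\epsilon|$ is the smallest one allowed. The claim follows from (b). For larger $|\epsilon|$ it is trivial.
\end{proof}

We put $e(p)=j-d$ if the height is defined and exceeds $d$, and $e(p)=0$ for all other bad points. If $e(p)>0$, then by (b), in suitable coordinates,
\begin{equation}\label{edge}
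\bar f\ \text{ is supported on or above the line through $(3,2)$ and $(j,0)$.}
\end{equation}

\begin{lem}\label{sum}
Let $B\ge2C$, where $C$ is a reduced conic or an irreducible cubic. If $C$ contains two bad points of heights $j_1,j_2$, then $j_1+j_2\le5\deg C$.
\end{lem}
\begin{proof}
We may assume $j_1,j_2\ge2$. Suppose first that $C$ is irreducible. Take its equation to be $u=y$ or $u=y-x^3$, with both points in the affine chart. Write $f=\sum a_b(x)u^b$, so that $\deg\bar a_2=6$. The infinitesimal action of $G$ changes $u$ along $C$ by any polynomial of degree at most $2$, respectively $4$. By Hensel's lemma we can remove the terms of $a_1$ of degrees $6,7,8$, respectively $6,\dots,10$. For the cubic, the terms of $a_1$ of degrees $11$ and $12$ come from $x^2y^4$ and $y^5$. These also give the terms of $a_0$ of degrees $14$ and $15$. Thus
\begin{equation}\label{dagger}
\deg a_0\le5\deg C,\ \text{ and the coefficients of $a_1$ in degrees $\ge6$ have size at most $|a_0|$.}
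\end{equation}
Apply Lemma \ref{local}(c) at both points, with $|\epsilon|$ minimal. Then $\deg A_1\le5$ and $A_1$ has two triple zeros, so $A_1=0$. Hence $A_0\ne0$, and it has at least $j_1+j_2$ zeros.

Now let $C=(x_0x_1=0)$, with bad points $(1:0:0)$ and $(0:1:0)$. Put $u=x_0x_1-\tau y$ with $\tau\in tR$, and use $(y,u)$ as local coordinates at both points. The coefficient of $y^4u$ is the same at the two points. Using $\tau$ and two translations at each point, Hensel's lemma makes the coefficients of $y^2u^2$, $y^3u$, $y^4u$ vanish at both. The part of total degree $6$ at one point is $(u+\tau y)^2$ times the part of total degree $4$ at the other. The latter is $\kappa y^4$ modulo $u^2$, for some $\kappa\in R$. So $y^6$ and $y^5u$ have coefficients $\kappa\tau^2$ and $2\kappa\tau$. By Lemma \ref{local}(a), $f$ has at least $j_1+j_2$ isolated zeros on the conic $u=0$. Hence $j_1+j_2\le10$.
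\end{proof}

\begin{lem}\label{line}
Let $\bar f=x^2(\bar\nu y^4+q(x)y^3+\cdots)$, with $q(0)=1$ and a bad point of height $j$ at the origin. If $j\ge7$, then $\bar\nu=0$. If $j=8$, then $q$ is also a square.
\end{lem}
\begin{proof}
The variables now have the opposite roles. Write $f=\sum a_i(y)x^i$, and translate $x$ to remove $xy^3$. Apply Lemma \ref{local}(c) with $|\epsilon|$ minimal. We have $\deg A_0\le5$, $A_1=\beta y^4$ and $\bar a_2=y^3(1+\bar\nu y)$. If $j\ge7$, this forces $A_0=\beta^2y^5/4\ne0$ and $\bar\nu=0$. So for some $\tau\in tR$,
\[a_0=\tau^2y^5+o(\tau^2),\qquad a_1=-2\tau y^4+o(\tau).\]

Let $\nu$ be the coefficient of $x^2y^4$ in $f$, and let $s$ be the larger of $\nu$ and $\tau$. Substitute $x=\tau\xi/s$ and $y=\eta/s$. Then $s^5f/\tau^2$ reduces to $\eta^3h$, where
\[h=\eta^2-2\xi\eta+\nu'\xi^2\eta+\xi^2q(\tau'\xi),\qquad (\nu',\tau')=(\overline{\nu/s},\overline{\tau/s})\ne(0,0).\]
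The series $\gamma$ of Lemma \ref{local}(b) can be constructed in the variables $\xi,\eta$, starting from the branch $h_\xi=0$. By uniqueness it restricts to the original one. So $b_0$ has at least $j$ zeros in $|\eta|<1$, and $h$ vanishes to order at least $j-3$ on that branch. If $j=8$, then $h$ has Milnor number at least $4$ at the origin. Its discriminant
\[\xi^2\bigl((2-\nu'\xi)^2-4q(\tau'\xi)\bigr)\]
then has order at least $5$ and degree at most $4$, so it vanishes. Hence $\tau'\ne0$ and $q$ is a square.
\end{proof}

\subsection{Reduced curves}
We need the following polygons $\Pi$. We write $\md\Pi$ for the number of lattice points, minus $3$, minus the number of one-parameter groups $x\mapsto x+sy^i$ or $y\mapsto y+sx^i$ preserving $\Pi$.
\begin{itemize}
\item The triangle $a+\lambda b\le4\lambda$ of a tail of type $\tW(\lambda)$. Here $\md\Pi=c-1$, except that $\md\Pi=13$ for $\lambda=3/2$.
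\item The quadrilateral with vertices $(0,0)$, $(j,0)$, $(3,2)$, $(0,4)$, for $1\le j\le5$. Here $\md\Pi=7+j$.
\item The polygon $\Pi(\delta,j)$ with vertices $(0,0)$, $(a_\delta,0)$, $(2,3)$, $(0,10-j)$, where $a_\delta=7,\frac{13}2,6,5$ for $\delta=0,1,2,3$. We allow $j=6,7,8$, and also $(\delta,j)=(3,5)$. Here $\md\Pi=22-\delta-j$.
\end{itemize}
Write an edge not on the axes as $w_1a+w_2b=d_w$, with $w$ primitive. By inspection,
\begin{equation}\label{37}
w_1+w_2+1\ge\tfrac37d_w>0.
\end{equation}

\begin{prop}\label{expected}
Consider bad points of type $\tE$, $\tZ$ or $\tW$ with $\alpha<4$.
\begin{enumerate}
\item[(a)] Let $g$ be a reduced polynomial with finite stabiliser, supported in one of these polygons $\Pi$ and meeting each edge not on the axes. If $g$ has such a bad point $p$, it has at most $\md\Pi-c(p)-e(p)$ moduli.
\item[(b)] A reduced root with two such bad points has at most $28-\sum(c(p_i)+e(p_i))$ moduli.
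\end{enumerate}
\end{prop}
\begin{proof}
Start from the toric surface of $\Pi$, respectively from $Q$. At each bad point extract the divisor of $v_p$. If $e(p)>0$, extract also the monomial valuation given by \eqref{edge}. Regard the resulting surface $V$ as a smooth orbifold. Let $\Sigma$ be the sum of the exceptional curves and, in (a), of the curves at infinity. Let $B_V$ be the strict transform of the curve.

Deformations of $(V,\Sigma,B_V)$ are governed by
\[\mathcal K=[\,T_V(-\log\Sigma)\to\Oh_{B_V}(B_V)\,],\]
and $\mathbb H^0(\mathcal K)=0$. Before blowing up, $-\chi(\mathcal K)$ equals $\md\Pi$, respectively $28$. The blow-ups are toroidal, and $\Oh(B_V)$ and $T_V(-\log\Sigma)$ have no higher direct images. Each blow-up thus lowers $-\chi$ by the number of monomials below the prescribed edges, minus the number of monomial vector fields that lower one of the weights. This difference is $c+e$. It remains to prove $\mathbb H^2(\mathcal K)=0$.

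The dual of $\mathbb H^2(\mathcal K)$ is $H^0(\tilde\Omega\otimes K_V)$. Here $\tilde\Omega$ is generated by $\Omega^1_V(\log\Sigma)$ and the logarithmic differential of a local equation of $B_V$. A nonzero section embeds $-K_V$ in the sheaf of logarithmic forms on a log resolution.

If $\lambda=7/3$ or $10/3$, this section vanishes along the exceptional curve $\PP(3,3\lambda)$. Indeed, $B_V$ is transverse to that curve. The restriction of $\Omega^1_V(\log(\Sigma+B_V))\otimes K_V$ to it has graded pieces $\Oh(-2-3\lambda)$ and $\Oh(3d-5-6\lambda)$. The second degree is $2$ or $5$, so neither piece has sections.

Let $M$ be $-K_V$ plus these special curves. A logarithmic cotangent bundle contains no big line bundle, by Bogomolov--Sommese vanishing \cite[Cor.~6.9]{EV}. We apply this on a smooth generically finite cover of $V$. So it suffices to show that $M$ is big.

For an extracted valuation $v$ with weights $(1,\lambda)$, let $q$ be the denominator of $\lambda$. Put $\nu_v=1+\lambda-1/q$, or $\nu_v=1+\lambda-2/3$ in the special cases. Then $M$ is big if there is an effective $\QQ$-divisor $\Xi\equiv-K$ on the original surface with $v(\Xi)>\nu_v$ for all $v$. Going through the nineteen types and the edges \eqref{edge} gives
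\[\nu_v\le\tfrac25\,v(B),\]
with equality only for $\tE(5/2)$, $\tZ(4/3)$, $\tW(5/4)$. The one exception is $\tE(8/3)$, where $\nu_v=\frac5{12}v(B)$.

(a) Take $\frac5{12}<\theta<\frac37$. By \eqref{37}, $\theta B$ plus an effective divisor at infinity is a suitable $\Xi$.

(b) Let $\ell(p)$ be twice the area of the union of the triangles $a+\lambda b<\nu_v$ at $p$. Counting sections shows that $M$ is big if $\ell(p_1)+\ell(p_2)<K_Q^2=8$. We have $\ell=25/6$ for $\lambda=8/3$, and $\ell\le11/3$ for all other $\lambda\le3$. So we may assume that $p_2$ is $\tZ(8/3)$, $\tE(10/3)$, $\tE(7/2)$ or $\tE(11/3)$, or that both points are $\tE(8/3)$. If $p_1$ is not $\tE(8/3)$, take $\Xi=(\frac25-\epsilon)B+10\epsilon L$, where $L$ is the line through $p_1$.

Now let $p_1$ be $\tE(8/3)$. It is unibranch, with delta invariant $7$. Curves of degree $7,8,9,10$ on $Q$ have arithmetic genus $6,9,12,16$. So the component through $p_1$ has degree at least $8$ and contains the singular branch at $p_2$. Its degree is then at least $9$. Degree $9$ is only possible for $\tE(7/2)$, and the residual line would meet the component with multiplicity $7$ at $p_2$, which is absurd. So $B$ is irreducible. The types $\tZ(8/3)$, $\tE(7/2)$, $\tE(11/3)$ have delta invariant $10$ and are excluded. Two cases remain.

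If $p_2$ is $\tE(10/3)$, there is a quartic $\Gamma$ with $v_{p_1}(\Gamma)\ge11/3$ and $v_{p_2}(\Gamma)\ge3$, since these are $5+3$ conditions. Take $\Xi=\frac7{25}B+\frac3{10}\Gamma$.

If $p_2$ is $\tE(8/3)$, we argue directly. We have $H^2(T_V(-\log\Sigma))=0$, so taking residues reduces the claim to $H^0(B_V,K_V)=0$. As $K_VB_V=0$, a nonzero section would trivialise $K_V|_{B_V}$. The two tangent vectors impose independent conditions on conics, because a conic containing both would meet $B$ in at least $12$ points. This says that $H^1(2K_V+B_V)=0$, and dually $H^1(-K_V-B_V)=0$. So the trivialisation of $-K_V|_{B_V}$ extends to a quartic with $v_{p_i}\ge10/3$, hence with $v_{p_i}\ge11/3$. It meets $B$ in at least $22>20$ points, a contradiction.
\end{proof}

\section{Counting the moduli of the tails}\label{tails}

Let $m^+(p)$ be the number of moduli of the collection of all tails above $p$. Let $m(p)$ be the same number relative to the field of definition of the leading form of $p$. By Lemma \ref{flips},
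\begin{equation}\label{total}
\dim D\le(\text{moduli of the root})+\sum_{p\in B}m(p).
\end{equation}

\begin{prop}\label{count}
Let $p$ have type $\tE$, $\tZ$ or $\tW$, with $\alpha\le6$ and tail $g$.
\begin{enumerate}
\item[(a)] If $g$ is not a bridge, then $m(p)\le c-1$. If $g$ is not a leaf either, the inequality is strict, or the type is $\tW(3/2)$ and $m^+(p)\le12$.
\item[(b)] Suppose that $g$ is not a bridge and $f_d=y^2(x^\alpha+\cdots)$. Let $g$ be supported on or to the left of the line through $(\alpha,2)$ and $(j,0)$, where $\alpha-2\le j<d$. Then $m(p)\le c-d+j$, with equality only for a leaf.
\item[(c)] If $p$ has height $j$, reached through $s$ bridges, then $m(p)\le5+\delta+j-s$. Equality requires the last tail to be a leaf. In particular $m(p)\le c-1+e(p)$ whenever $\alpha<4$.
\item[(d)] Let $g$ be a bridge with $r$ bad points, and put $h=\alpha-\sum\alpha_i$. Then $m(p)\le c_\alpha-4h-r$ in type $\tZ$, and $m(p)\le c_\alpha-4h-r-1$ in type $\tE$.
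\end{enumerate}
\end{prop}
\begin{proof}
We use induction, starting from the leaves. A leaf is a nonzero point of $S$ up to scaling, which gives (a). For (b), let $S$ be spanned by the monomials other than $x^{\alpha-1}y^2$ and the $x^{\alpha+i}y$. Then $d-1-j$ of the coefficients vanish.

A bridge with $\alpha=3$ has the form $y^2(x^3+(x+s_0)y)$ or $y^2(x^3+y^2+(s_1x+s_0)y)$. If it joins $\delta$ to $\delta'$, it has $\delta-\delta'-1$ moduli. So (c) follows from (a) and (b).

Let $g$ have type $\tW$ and be neither a leaf nor a bridge. Proposition \ref{expected}(a) and induction give $m^+(p)\le\md\Pi-1$. This proves (a) and (b) in this type.

Now let $g$ have type $\tE$ or $\tZ$, with $r\in\{1,2\}$ bad points. Put $\varepsilon=0$, respectively $1$. Consider the Weierstrass form $Y^3+FY+H$ of $g$, and let $J=F^3/H^2$. In type $\tZ$ it is obtained from $Y=(x-x_*)y$. It is then singular over $x_*$, and together with $x_*$ it determines $g$. By induction $m(p_i)\le c_{\alpha_i}-1$. If $p_i$ has type $\tZ$ and reduced leading form, then $m(p_i)\le c_{\alpha_i}-2$.

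\emph{Suppose that $J$ is not constant.} Then $\Phi=3F'H-2FH'$ is nonzero of degree at most $c_\alpha-n$, where $n=1$ in (a). In (b) we can take $n=d-j$, because $J+27/4$ vanishes to at least that order at infinity. The finite critical points of $J$, and the common zeros of $F$ and $H$, are zeros of $\Phi$. By Riemann's existence theorem, $g$ is determined up to finitely many choices by $f_d$ and the values of $J$ at the zeros of $\Phi$. The values $0$, $\infty$, $-27/4$ carry no modulus.

Below $p_i$ we have $\ord\Phi\ge c_{\alpha_i}$. If $\alpha_i$ is not an integer, the value of $J$ there is $0$ or $\infty$. If it is an integer, then $\ord\Phi\ge c_{\alpha_i}+1$, and the value is $-27/4$ when the leading form is not reduced. In type $\tZ$, if no bad point lies over $x_*$, then $x_*$ is a zero of $\Phi$ which is multiple or has $J=-27/4$. Adding the numbers $m(p_i)$, we get
\[m(p)\le c_\alpha-n-r-\varepsilon=c-n-r.\]
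This proves (a) and (b).

\emph{Suppose that $J$ is constant.} Then $(F,H)$ is $(0,\phi)$, $(\phi,0)$ or $(s_2\phi^2,s_3\phi^3)$. Here $\deg\phi=q\alpha$, with $q=3,2,1$ respectively. Put $h=q(\alpha-\sum\alpha_i)$. The polynomial $\phi$ has at most $r+h$ distinct zeros, so the Weierstrass form has at most $r+h-2$ moduli relative to $f_d$.

The number $c_\alpha$ grows by at least $1,2,5$ when $\alpha$ grows by $\frac13,\frac12,1$. Moreover $c_{\alpha_1}+c_{\alpha_2}\le c_{\alpha_1+\alpha_2}$, since the $q\alpha_i$ are integers. If $g$ is reduced, we get
\[m(p)\le h-2+\textstyle\sum c_{\alpha_i}\le c_\alpha-2.\]
In type $\tZ$ this improves by one. Indeed, either some $p_i$ has type $\tZ$ and reduced leading form, or $x_*$ is a further zero of $\phi$, which is multiple if $q=3$. Case (b) does not arise for these reduced tails.

If $g$ is a bridge, then $q=1$ and $c_\alpha=5h+\sum c_{\alpha_i}+r-1$. The choice of $x_*$ adds at most $\varepsilon$ moduli. This gives (d).
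\end{proof}

\section{There are at most 58 boundary divisors}\label{upper}

We now assume $\dim D=27$ and go through the possible roots. If there is no bad point, then $X_0$ is the hypersurface $z^2=\bar f$. Curves with a point of multiplicity at least $3$ have codimension at least $2$. So $B$ is the general curve through the vertex, which gives one divisor.

\subsection{Points of type $\tN$ do not occur}
Let the origin have type $\tN$, and let $L$ be the line through it. On $Q\setminus L$ the form $\bar f$ is a quintic $g_1(x_0,y)$. Its top part is the same binary quintic as that of the tail $g_2$. The strict transform of $L$ has degree $0$ for $K_V+\Delta_V$, and contracting it gives the plane of $g_1$.

After a translation, the substitution $(x_1,y)\mapsto t^\omega(x_1,y)$ gives another root, in which $g_1$ and $g_2$ are interchanged. If $g_1$ is a cone, we first make this substitution at its vertex. So we may treat both $g_i$ as tails of type $\tN$. Let $m_i,m_i^+$ be the corresponding numbers of moduli. Lemma \ref{flips} gives
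\[\dim D\le\min(m_1+m_2^+,\ m_1^++m_2).\]
A leaf has $m_i\le12$ and $m_i^+\le14$. If $g_i$ is neither a leaf nor a bridge, then $m_i^+\le13$ by Propositions \ref{expected} and \ref{count}. So $\dim D\le26$ unless there is a bridge.

Let $g_2$ be a bridge of height $j_2$, whose bad point has invariant $\delta$. It has at most $3-\delta$ moduli, so $m_2^+\le8+j_2$. Put $j=\max(j_2,6)$. By \eqref{edge}, or by Lemma \ref{line} if the double direction is that of $L$, the polynomial $g_1$ is supported in $\Pi(3,j)$ in suitable coordinates. For $j=6,7,8$ this says, respectively, that $g_1$ meets the neck doubly at the corresponding point, is singular there, or has a square tangent cone there.

If $g_1$ is not a bridge, then $m_1\le18-j$. This is a direct count for a leaf and follows from Propositions \ref{expected} and \ref{count} otherwise. If $g_1$ is a bridge with the same double direction, then $j_1+j_2\le10$ by Lemma \ref{sum}. In the remaining case we can write
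\[g_1=y^2\bigl(x^3+(x^2+s_1x+s_0)y+s_2y^2\bigr),\]
where $x=0$ is the double direction of $g_2$. The conditions $\delta\ge1$ and $\delta=2$ at the origin impose $s_0=0$ and then $s_1=0$. The conditions $j\ge7$ and $j=8$ impose $s_2=0$ and then $s_1^2=4s_0$. The $s_i$ are not all zero and are taken up to scaling. Hence $m_1^+\le13+j_1-j_2$, and by symmetry $m_2^+\le13+j_2-j_1$.

In every case $\dim D\le26$. From now on there is no point of type $\tN$.

\subsection{A bad point on a double line}
Let $p$ lie on a double line $L$ and have height $j$. Put $j'=\max(j,6)$. By Lemma \ref{line}, on $Q\setminus L$ the form $\bar f$ is supported in $\Pi(\delta,j')$. If $p$ is the only bad point, then
\[\dim D\le(22-\delta-j')+(5+\delta+j-s).\]
The value $27$ requires the tail to be a leaf with $6\le j<d$. This is row V. If there is a second bad point and $B-2L$ is reduced, Proposition \ref{expected}(a) lowers the bound to $26$.

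\subsection{Two bad points}
If $B$ is reduced, Propositions \ref{expected}(b) and \ref{count}(c) give $\dim D\le26$. Otherwise write $B=2C+B'$ with $B'$ reduced. By Lemma \ref{two} and the previous subsection, $\deg C\ge2$ and both points lie on $C$. Each is a smooth point of $C$ with $(B'C)_p=3$, or a cusp of $C$. A cusp has leading form $(y^2+x^3)^2$, so its tail is not a bridge and $m(p)\le12$.

\emph{Degree $2$.} If $C$ is smooth, then $\bar f=y^2(y^3+q_2y^2+q_4y+x^3)$ with $\deg q_i\le i$. The types force $\delta_1+\delta_2$ coefficients of $q_4$ to vanish. So the root has at most $7-\delta_1-\delta_2$ moduli. If $C$ is singular, then $B'$ has $10-\delta_1-\delta_2$ coefficients, acted on by a group of dimension $4$. This gives one modulus less. Thus
\[\dim D\le17+j_1+j_2\le27\]
by Lemma \ref{sum}. Equality requires a smooth conic and two leaves with $j_1+j_2=10$. This is row VII. The pairs $(8,2)$, $(7,3)$, $(6,4)$, $(5,5)$ give $3+3+6+6=18$ cases.

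\emph{Degree $3$.} The quartic $B'$ meets a line in $2$ points and a conic in $4$. So $C$ is an irreducible cubic $u=0$, and $B'$ avoids the vertex. Since $p_a(B')=1$, we have $\delta_1+\delta_2\le2$. The stabiliser of $C$ allows us to fix the two points. Then $B'$ is determined up to adding $\ell u$, with $\ell$ linear, and the root has at most $2-\delta_1-\delta_2$ moduli. So
\[\dim D\le12+j_1+j_2\le27.\]
Equality requires two leaves of heights $7$ and $8$. This is row VIII.

\emph{Degree $4$.} Since $B'C=4$ and $p_a(C)=1$, one point is a cusp and the other is $\tE(3)$. The cuspidal quartic is unique up to $G$, and $B'$ is determined by its point of triple contact. So $\dim D\le1+12+13$.

\emph{Degree $5$.} Both points are cusps. Curves of degree $5$ have $4$ moduli, and a cusp imposes two conditions. So $\dim D\le2+12+12$.

\subsection{One bad point}
It remains to treat a single bad point $p$, not on a double line. Suppose that its triple tangent is a line of $Q$. Then $p$ has one of the four types of Lemma \ref{tangent}. Counting monomials, the root has at most $27-c$ moduli, and $\dim D\le26$.

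Otherwise we can choose coordinates so that $v_p$ is monomial in $(x,y-\gamma(x))$, where $x^3\mid\gamma$ and $\deg\gamma<\lambda$. If $\gamma\ne0$, B\'ezout's theorem for the conic $y=0$ gives $\ord\gamma=3$. Using $G$ we get $\gamma\equiv x^3$ modulo $x^5$. If $\gamma\ne x^3$, B\'ezout's theorem for the cubic $u=0$ shows that the type is $\tE$ and that we may assume $\gamma\equiv x^3+x^5$ modulo $x^6$.

\emph{The case $\gamma=0$, $\lambda\le3$.} All monomials below the Newton polygon lie in $P$. So the root has at most $28-c-e(p)$ moduli. It has at most $27-c$ if the leading form is not reduced. Apart from $\tZ(3)$, which is treated below, Proposition \ref{count} leaves two possibilities. Either the tail is a leaf, as in row II, or it is a bridge followed by a leaf with $j>d$, as in row VI. The exception in Proposition \ref{count}(a) gives at most $14+12$, because the root has $14$ moduli relative to its leading form.

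\emph{The case $\gamma=0$, $\lambda>3$.} The leading form contains a monomial of $P$ with $b\le2$. For $\tE(10/3)$ and $\tE(7/2)$ the root has at most $27-c$ moduli, which is too few. The other possibilities are
\[\tE(4),\ \tZ(7/2),\ \tE(5),\ \tE(6),\ \tZ(4),\ \tZ(5),\]
with at most $9,7,7,6,6,5$ moduli. The first two give row III. In the last four, $y=0$ is a double conic.

\emph{The case $\gamma=x^3$.} The set $P'$ shows that $3<\lambda\le5$, with at most $28-c$ moduli, or that the type is $\tE(6)$. The types $\tE(\lambda)$ with $\lambda<5$ complete row II. For $\tZ(5)$ and $\tE(6)$ the cubic is a double component.

Every form of degree $n$ has $v_p\le n\max(\frac32,\frac\lambda3)$. Sections of $n(K_V+\Delta_V)$ on the root need $v_p\ge n(\frac\alpha2-1)$. So $K_V+\Delta_V$ is not big for $\tE(6)$ and for $\tZ(\lambda)$ with $\lambda\ge4$. In these cases $\dim D\le m^+(p)$. For $\tZ(\lambda)$ with $4\le\lambda<5$ this is at most $26$.

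\emph{The case $\gamma\equiv x^3+x^5$.} The leading form for the weights $(1,5)$ is $(u-x^5)^3$, so
\[\bar f=u^3-3x^2yu^2+3xy^3u-y^5+s\,xu^3+s'y^2u^2.\]
The part of weight $16$ is $xu^2(su+s'x^5)$. If $s=s'=0$, the part of weight $17$ restricts to $x^{17}$ on $u=x^5$. Hence $\lambda=16/3$ if $s+s'\ne0$, $\lambda=11/2$ if $s=-s'\ne0$, and $\lambda=17/3$ if $s=s'=0$. The root has at most $2,1,0$ moduli, which is $28-c$ in each case.

\begin{lem}\label{loss}
We have $\dim D\le26$ for $\tZ(3)$. If $\gamma\ne0$, the same holds for $\tZ(\lambda)$ with $3<\lambda<4$, and for $\tE(5)$, $\tE(16/3)$, $\tE(11/2)$.
\end{lem}
\begin{proof}
In type $\tZ$ put $\lambda_0=3$ and $C=(y=0)$. In type $\tE$ put $\lambda_0=5$ and $C=(u=0)$. On the root, $C^2<0$, and $(K_V+\Delta_V)C$ equals $(3-\lambda)/2\lambda$, respectively $(5-\lambda)/\lambda$. By Lemma \ref{flips} we may contract $C$.

The affine surface $Q\setminus C$ has a $\mathbb G_a$-action that preserves the valuation with slope $\lambda_0$ and does not come from $G$. In type $\tZ$ it is $x_0\mapsto x_0+sx_1^3/y$. In type $\tE$ it is $x_1\mapsto x_1+sy^2/u$, with $y$ and $u$ fixed. It preserves the linear system of branch curves for $\lambda_0$, since that system has degree $0$ on $C$.

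For $\lambda_0<\lambda<\lambda_0+1$, the valuation $v_p$ is determined by a point on the neck for $\lambda_0$. We take the stabiliser of this point in the enlarged group. In all cases the group acting on the contracted pairs has dimension at least one more than the stabiliser of $v_p$ in $G$. So the bound for the root drops by one. For $\tZ(3)$ a bridge may have $m(p)=c$, but then the leading form is not reduced and the root loses a further modulus.
\end{proof}

\begin{lem}\label{long}
Let $p$ lie on a double conic or cubic $u=0$ as above. Put $j_0=11$ for a conic with $\alpha=5$, $j_0=10$ for a conic with $\alpha=6$, and $j_0=15$ for a cubic with $\alpha=6$. Then $m(p)\le c-d+j_0$, with equality only for a leaf.
\end{lem}
\begin{proof}
As in Lemma \ref{sum}, use $G$ to remove $x^{\alpha-1}u^2$ and the terms $x^{\alpha+i}u$ with $0\le i\le2$, respectively $0\le i\le4$. A nontrivial $U$-translate of $f_d$ contains one of these monomials, or a monomial outside $P$, respectively $P'$. So the tail is computed in the coordinates $(x,u)$, and it is supported in $P$, respectively $P'$. If it is not a bridge, Proposition \ref{count}(b) applies. If it is a bridge, its double section is $u=0$, for the same reason. We then use the notation of Proposition \ref{count}(d).

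If $h=0$ and $r=1$, the type passes from $\tZ$ to $\tE$ with the same $\alpha$. The argument applies again to the next tail, for which $c-d$ is smaller by one.

If $h=0$ and $r=2$, then $\alpha=6$, and \eqref{dagger} still holds in the coordinates of the tail. The proof of Lemma \ref{sum} gives $j_1+j_2\le j_0$. By Proposition \ref{count}(c), $m(p)\le c-d-1+j_0$.

If $h\ge1$, Proposition \ref{count}(d) gives strict inequality, except for the conic with $\alpha=6$ and $h=1$. There the next point has $\alpha=5$, and its tail is again computed in global coordinates. The bound for $\alpha=5$ then gives $m(p)\le c-d+9$.
\end{proof}

For double conics, Lemma \ref{long} gives row IV. For the double cubic it gives $\dim D\le26$ in type $\tE(6)$. We have proved the following.

\begin{prop}\label{cases}
If $\dim D=27$, the degeneration belongs to one of the $55$ cases in rows {\rm II--VIII}, or to one of three further cases: no bad point, $\tZ(5)$ on a double cubic, or $\tE(17/3)$. In the last two cases the tail is a leaf. In each case the equations of the root and the tails are, up to isomorphism, generic in an irreducible family with $27$ moduli.
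\end{prop}

\section{The 58 divisors exist}\label{exist}

We first realise the general data of rows II--VIII. By Bertini's theorem the general root has only the prescribed bad points, and the general last tail is a leaf. Adding a general form times a high power of $t$ makes the generic fibre smooth.

\begin{ex}[Rows II, III, IV, VI, VII]\label{toric}
In rows III and IV, and in row II with $\lambda\le3$, cut $P$ along the line $a+\lambda b=d$. In rows VI and VII, cut it along three rays from $(3,2)$. Two rays carry the leading forms, and the third passes through $(j,0)$, respectively $(j_1,0)$. In row VII the second bad point is $(0:1:0)$.

Let $\varphi\ge0$ be a convex piecewise linear function with these domains of linearity, vanishing on the cell of the root. Take
\[f=\sum s_{ab}\,t^{\varphi(a,b)}x^ay^b\]
with general $s_{ab}$. This produces the general data. In row III the missing monomial $x^{11}$ can be removed from any general tail by a substitution $y\mapsto y+sx^3$. In row IV with $\alpha=5$, the same substitution exchanges $x^{11}$ for $x^8y$. For row II with $\lambda>3$, use the basis indexed by $P'$ instead.
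\end{ex}

\begin{ex}[Row V]
Take a general root. If $j\ge7$, arrange that $x^3y^3$ is absent. Write $\bar f=x_0^2x_1^2h+h'$, where no monomial of $h'$ is divisible by $x_0^2$. Put $u=x_0x_1-\tau y$, and expand $u^2h+h'$ in the local coordinates $(y,u)$. The coefficient of $y^j$ has size $|\tau|^{2j-10}$. Choose the radius $r$ of $y$ with $r^{d-j}=|\tau|^{2j-10}$.

The monomials in $y,u$ of total degree at most $5$ are global forms of degree $10$. So their coefficients can be adjusted freely by elements of $tR$. The coefficients of $y^i$ for $6\le i<j$ can be prescribed by adding small multiples of $x^3y^3$ and $x^4y^3$. The only other monomials of weight less than $d$ are the $y^i$ with $i>j$ and, in type $\tE(3)$, the monomial $y^5u$. The former have coefficients of size at most $|\tau|^{2i-10}<r^{d-i}$. The coefficient of $y^5u$ has size at most $r^{3/2}<r$. So none of them appears in the tail, and we obtain the general leaf of height $j$.
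\end{ex}

\begin{ex}[Row VIII]
Let $u=y-x^3$, let the bad points be $x=\xi_1,\xi_2$, and write $f=\sum a_b(x)u^b$. We use the radii $|t|$ and $|t|^2$. The shape of $P'$ allows us to prescribe successively $a_0$, then $a_1$ modulo $(x-\xi_1)^5(x-\xi_2)^6$, and then $a_2$ modulo $(x-\xi_1)^3(x-\xi_2)^3$.

Let $a_0$ be $t^2$ times a monic polynomial with $7$ zeros in the first disc and $8$ in the second. Choose the jets of $a_1$ and $a_2$ according to the desired tails. The one uncontrolled coefficient, that of $(x-\xi_1)^5u$, is divisible by $t^2$ and does not appear in the tail. We obtain general leaves of heights $7$ and $8$.
\end{ex}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The stable limits.} Let $T$ be the triangle with vertices $(2,2)$, $(4,2)$, $(2,3)$. It is the polygon of $2K_Q+B$. For the subdivisions of $P$ in Example \ref{toric} the blown-up threefold is toric. Its lc model is the toric degeneration given by the induced subdivision of $T$. Every cell meets the interior of $T$, so all components survive. The log canonical class is nef before passing to the lc model, unless $\alpha>4$.

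In row V the log canonical class is nef, and only the double line is contracted. In row II with $3<\lambda<5$ it is ample. Indeed, the curves $y=0$ and $u=0$ have no common component, and $\frac\alpha2-1<\min(\frac32,\frac\lambda3)$. In row VIII its restriction to the root is $\frac13C+\frac12(E_1+E_2)$, where $C$ is the strict transform of the cubic and the $E_i$ are the necks. It is positive on these three curves, whose complement is affine, so it is ample.

\emph{The dimension is $27$.} We check that each $(V,\Delta_V)$ is determined by $X_0$ up to countably many choices. A leaf is either unchanged or blown up. Every contracted curve of degree $0$ lies in the branch curve. It therefore has negative discrepancy over the contracted pair, and there are only countably many such divisors. There remain the roots with $\alpha>4$ in rows III and IV. These contract to the toric surface of the corner of $T$ at $(2,3)$. The connected group of automorphisms preserving the neck is generated by the torus and $x_0\mapsto x_0+sx_1$. It lifts to $V$, so no modulus is lost.

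\emph{Each case gives at most one divisor.} By Proposition \ref{cases} it suffices to see that the equations of the root and the tails determine $X_0$. In the nef cases, $X_0$ is the canonical model of the surface glued from the corresponding double covers.

In the other cases the blow-up can be made in fixed global coordinates. For row IV and for $\tZ(5)$ on a cubic, this was shown in Lemma \ref{long}. For $\tZ(7/2)$ the same argument works after removing $y^3,x^8,x^9,x^{10}$. For $\tE(17/3)$ it holds because the $5$-jet $y=x^3+x^5$ has finite stabiliser in $G$, and so has an open orbit in the $7$-dimensional space of jets. Thus the blown-up threefold and its lc model do not depend on $f$, up to base change. The given equations then determine $X_0$.

\emph{The divisors are distinct.} By the volume of a component we mean the self-intersection of $K_{X_0}$ on it. A leaf outside rows III and IV has volume $(\alpha-2)^2/2\lambda$. The root in rows III and IV has volume $(2+3\lambda-d)^2/\lambda(\lambda-2)$. The volumes add up to $1$. In rows II--V, in the order of Table \ref{list}, the smaller volume is as follows:
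\begin{align*}
\text{II}:\quad&\tfrac1{42},\tfrac1{20},\tfrac1{12},\tfrac16,\tfrac4{15},\tfrac9{28},\tfrac{25}{66},\tfrac12,\tfrac{29}{78},\tfrac{11}{36},\tfrac5{21};\quad
\tfrac1{24},\tfrac1{12},\tfrac2{15},\tfrac14,\tfrac8{21},\tfrac9{20},\tfrac{23}{48};\quad
\tfrac1{10},\tfrac16,\tfrac13,\tfrac7{15},\tfrac5{14};\\
\text{III}:\quad&\tfrac12,\tfrac4{21};\qquad
\text{IV}:\quad\tfrac4{15},\tfrac16,\tfrac18,\tfrac1{15};\qquad
\text{V}:\quad\tfrac16,\tfrac16,\tfrac16,\tfrac14.
\end{align*}
In rows VI--VIII the leaves have volumes $\frac16,\frac14,\frac13$ for $\delta=0,1,2$. The two kinds of bridges have volumes $\frac1{12}$ and $\frac16$.

The volumes and the numbers of moduli of the components separate all $55$ cases, except for two pairs. The first is $\tW(4/3)$ in row II and $\tE(3)$ with $j=6$ in row V. Only the latter has a zero-dimensional lc centre. The second pair consists of the two cases $\tE(4)$. Bicanonical forms on a resolution of the root component correspond to conics with $v_p\ge4$. So this component has $P_2=0$ in row II and $P_2=1$ in row III.

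Thus rows II--VIII give $55$ distinct divisors, all with reducible general surface. By Proposition \ref{cases} there are at most three others. The three T-divisors of \cite{FPRR,CFPRR} are distinct boundary divisors of $\overline\gM$ with irreducible general surface. They complete the list.
\end{proof}

\begin{rmk}\label{typeB}
The eight divisors of \cite{GPSZ} are the cases of row II with $\alpha<3$. The divisor of \cite{CFPR}, glued from an Enriques surface and a K3 surface, is the case $\tE(4)$ of row III.

The surfaces in the case $\tE(4)$ of row II are also $2$-Gorenstein, and their general canonical curve is a union of two elliptic curves. They are therefore of type B in the terminology of \cite{CFPR}. The arXiv version of that paper states that the surfaces of type B form a single divisor, whereas we find two. The second one can be checked directly. With $u=x_0y-x_1^3$, its root is the general linear combination of
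\[x_0u^3,\ x_1u^3,\ x_1^4u^2,\ x_1^2yu^2,\ y^2u^2,\ x_1^5yu,\ x_1^3y^2u,\ x_1y^3u,\ x_1^6y^2,\ x_1^4y^3,\ x_1^2y^4,\ y^5.\]
This curve has $9$ moduli, and its leading form is a general cubic in $u$ and $x^4$. The corresponding component has $P_2=0$, so it is not an Enriques surface. Our proofs do not use \cite{CFPR}.
\end{rmk}

\end{document}
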